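\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Ha}{\mathcal{K}}
\newcommand{\La}{\mathcal{L}}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\ph}{\varphi}
\newcommand{\veps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{$L^{p}$ regularity for wave equations on polyhedra}
\author{Claude}
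\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Dirichlet and Neumann wave equations on a bounded polyhedron in $\R^{n}$, $n\geq2$, with no assumption on its convexity or its angles. We show that at all times the propagator factors through the Euclidean propagator, by means of operators that are bounded on $L^{p}$ for every $1<p<\infty$. It follows that the fixed-time estimates of Peral and Miyachi hold on every polyhedron, including the endpoint regularity. So do the Euclidean local smoothing and Strichartz estimates, and Sogge's spectral cluster estimates.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article determines the fixed-time $L^{p}$ regularity of waves in a polyhedron.

On $\R^{n}$, a wave loses $(n-1)|\frac12-\frac1p|$ derivatives in $L^{p}$. This is due to Peral \cite{Peral} and Miyachi \cite{Miyachi}, and Seeger, Sogge and Stein \cite{SSS} proved the same on closed manifolds. In a polyhedron, a wave is also reflected by the faces and diffracted by edges and corners of every codimension, and the diffracted waves are diffracted again. Much is known about the resulting singularities \cite{Vasy,MVW}, but these results do not give $L^{p}$ bounds.

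For short times, a polyhedron can be replaced by its tangent cones. However, $L^{p}$ estimates for short times cannot be composed, because their losses add up. The same difficulty occurs on a single cone, since waves on a cone are governed by waves on its cross section up to time $\pi$, and the cross section is again a polyhedron.

Hassell and Rozendaal \cite{HR} met an obstacle of this kind for wave equations with $C^{1,1}$ coefficients. They overcame it by running the whole iteration in spaces on which the approximate propagators lose nothing, and by returning to $L^{p}$ only at the end. We apply their idea to singular boundaries.

\subsection{Setting}

Let $\Omega\subseteq\R^{n}$, $n\geq2$, be a \emph{bounded polyhedron}, by which we mean the interior of a finite union of compact convex polytopes of dimension $n$. Let $L\geq0$ be the Dirichlet or the Neumann Laplacian on $\Omega$. The solutions of
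\[
(\partial_{t}^{2}+L)u=0,\qquad u(0)=f,\qquad \partial_{t}u(0)=g,
\]
are described by the group $e^{it\sqrt{L}}$. We measure regularity in the Sobolev spaces $H^{\sigma,p}(\Omega)$ with norm $\|(1+L)^{\sigma/2}f\|_{p}$, and we write $s(p):=\frac{n-1}{2}|\frac12-\frac1p|$. The problem is whether
\begin{equation}\label{eq:fixed}
e^{it\sqrt{L}}:H^{2s(p),p}(\Omega)\to L^{p}(\Omega),\qquad 1<p<\infty.
\end{equation}

For domains with boundary, sharp estimates of this type were obtained by Smith and Sogge \cite{SS94} outside a smooth strictly convex obstacle. On exact cones one has the functional calculus of Cheeger and Taylor \cite{CT}. For cones with smooth cross section, M\"uller and Seeger \cite{MS} proved estimates in mixed norms, and Li \cite{Li} obtained $L^{p}$ estimates. For polygons, Blair, Ford and Marzuola proved the Strichartz estimates \cite{BFM13} and the spectral cluster estimates \cite{BFM18}. These concern data in $L^{2}$, so short time intervals can be chained by unitarity. The structure of singly and doubly diffracted waves in the plane was analyzed in \cite{FHH}.

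To our knowledge, \eqref{eq:fixed} was open for general $t$ even on polygons, apart from those to which the method of images applies. For general polyhedra of dimension $n\geq3$ we know of no earlier proof of the sharp Strichartz or spectral cluster estimates either.

\subsection{Invariant spaces}

The spaces used in \cite{HR} are the Hardy spaces for Fourier integral operators $\mathcal{H}^{p}_{FIO}(\R^{n})$ of Smith \cite{Smith} and of Hassell, Portal and Rozendaal \cite{HPR}. They are defined through wave packets, which have no obvious counterpart near a corner.

We use instead the moving spaces $e^{it\sqrt{L}}L^{p}$. These make sense on every domain, and the propagator carries one to the next without loss. The difficulty now lies in showing that they are \emph{local}: a cutoff near a point should map the space of $\Omega$ into the space of the tangent cone at that point, however many diffractions have occurred before time $t$. This locality is what we prove.

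\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $\Omega\subseteq\R^{n}$ be a bounded polyhedron. Then there exist $m\geq1$ and bounded operators $E:L^{2}(\R^{n};\C^{m})\to L^{2}(\Omega)$ and $B(t):L^{2}(\Omega)\to L^{2}(\R^{n};\C^{m})$ such that
\begin{equation}\label{eq:factor}
e^{it\sqrt{L}}=E\,e^{it\sqrt{-\Delta}}\,B(t)\qquad(t\in\R).
\end{equation}
For all $1<p<\infty$ and $\sigma\in\R$, the operator $E$ maps $W^{\sigma,p}(\R^{n};\C^{m})$ boundedly to $H^{\sigma,p}(\Omega)$, and $B\in C^{\infty}\big(\R;\La(H^{\sigma,p}(\Omega),W^{\sigma,p}(\R^{n};\C^{m}))\big)$.
\end{theorem}

\begin{corollary}\label{cor:main}
Let $\Omega\subseteq\R^{n}$ be a bounded polyhedron and $I$ a bounded interval.
\begin{enumerate}
\item\label{it:fixed} The estimate \eqref{eq:fixed} holds for all $1<p<\infty$, uniformly in $t\in I$.
\item\label{it:smoothing} Let $\frac{2(n+1)}{n-1}\leq p<\infty$, or $4\leq p<\infty$ if $n=2$. Then for all $\sigma>2s(p)-\frac1p$,
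\[
\|e^{it\sqrt{L}}f\|_{L^{p}(I\times\Omega)}\lesssim\|f\|_{H^{\sigma,p}(\Omega)}.
\]
\item\label{it:strichartz} Let $2\leq r\leq\infty$ and $2\leq q<\infty$ satisfy $\frac2r+\frac{n-1}{q}\leq\frac{n-1}{2}$. Then
\[
\|e^{it\sqrt{L}}f\|_{L^{r}(I;L^{q}(\Omega))}\lesssim\|f\|_{H^{\sigma,2}(\Omega)},\qquad\sigma=n(\tfrac12-\tfrac1q)-\tfrac1r.
\]
\item\label{it:cluster} For all $2\leq q\leq\infty$ and $\lambda\geq1$,
\[
\|\mathbf{1}_{[\lambda,\lambda+1]}(\sqrt{L})f\|_{q}\lesssim\lambda^{\max(s(q),\,n(\frac12-\frac1q)-\frac12)}\|f\|_{2}.
\]
\end{enumerate}
\end{corollary}

The exponent in \eqref{it:fixed} cannot be lowered, since for short times the waves issuing from an interior ball are Euclidean waves. The ranges in \eqref{it:smoothing} are those of Bourgain and Demeter \cite{BD} and of Guth, Wang and Zhang \cite{GWZ}. Any further Euclidean local smoothing estimate, such as the one announced in \cite{OpenAI} for $n=3$, transfers in the same way. Part \eqref{it:cluster} is Sogge's estimate \cite{Sogge}. Note that \eqref{it:strichartz} and \eqref{it:cluster} fail in general for domains with smooth boundary \cite{Ivanovici,SS07}.

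On cones the factorization is exact, and hence global in time.

\begin{theorem}\label{thm:conemain}
Let $L$ be the Dirichlet or Neumann Laplacian on a polyhedral cone $M\subseteq\R^{n}$, $n\geq1$. Then there exist $m\geq1$ and operators $W:L^{p}(M)\to L^{p}(\R^{n};\C^{m})$ and $V:L^{p}(\R^{n};\C^{m})\to L^{p}(M)$, bounded for all $1<p<\infty$, such that $VW=I$ and $WF(L)=F(-\Delta)W$ for every bounded Borel function $F$. In particular,
\[
\|F(L)\|_{L^{p}(M)\to L^{q}(M)}\lesssim\|F(-\Delta)\|_{L^{p}(\R^{n})\to L^{q}(\R^{n})}\qquad(1<p,q<\infty).
\]
\end{theorem}

The closest precedents for Theorem \ref{thm:conemain} are Guy's transplantation theorem for Hankel transforms \cite{Guy}, the conjugation operators for inverse square potentials in \cite{BPST}, and the $L^{p}$ bounds for intertwining operators of scale invariant electromagnetic Hamiltonians in \cite{FSWZZ,DGZ}. The idea of intertwining by a product of two Hankel transforms comes from this line of work. In our situation the two cross sections have unrelated spectra, so their eigenfunctions cannot be paired off.

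We make no claim about \eqref{eq:factor} for $p=1$ or $p=\infty$, and we do not treat curved faces.

\subsection{Overview of the proof}

Let $\G$ be the class of operators that map the moving spaces of one domain into those of another, smoothly in $t$. A partition of unity defines a map $J$ from functions on $\Omega$ to functions on finitely many tangent cones, with a left inverse. Conjugating the propagators of the cones by these maps gives a parametrix. If the transition maps between the cones belong to $\G$, then so does the error, and successive approximation removes it without loss. This is the scheme of \cite[Sections 7--9]{HR}, with $J$ in the role of the wave packet transform and the propagators of the cones in the role of the flow on phase space.

Our argument differs from that in \cite{HR} in how the error is bounded. We have no symbol calculus, and we use induction on the dimension instead. The \emph{first} step shows that an operator in $\G$ between two cross sections induces an $L^{p}$ bounded intertwiner between the cones over them. The \emph{second} step deduces that cutoffs on these cones belong to $\G$. The \emph{third} step carries this conclusion from cones to their spherical analogues, by Penrose's conformal compactification \cite{Penrose}. The iteration above then applies to spherical polyhedra, which are the cross sections in the next dimension.

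\subsection{Organization of this article}

Section \ref{sec:polyhedra} contains background on polyhedra. In Section \ref{sec:invariant} we define $\G$ and state the three steps just described. Section \ref{sec:iteration} derives the main results from them. The steps themselves are proved in Sections \ref{sec:transplant}, \ref{sec:cones} and \ref{sec:suspensions}. Appendix \ref{app} contains two formulas for Bessel functions and a commutator estimate.

\subsection{Notation}

Unless stated otherwise, $p$ ranges over $(1,\infty)$. We write $\lb\lambda\rb=(1+\lambda^{2})^{1/2}$, and $\La(X,X')$ for the bounded operators from $X$ to $X'$. The notation $O(\Lambda^{-\infty})$ means $O(\Lambda^{-j})$ for every $j$. Implicit constants may depend on the domains and the exponents. One boundary condition, Dirichlet or Neumann, is fixed throughout.

\section{Polyhedra and their Laplacians}\label{sec:polyhedra}

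Here we fix the class of domains for the induction and recall their functional calculus.

\subsection{Definitions}

A \emph{polyhedral set} in $\R^{d}$ is the interior of a finite union of closed convex polyhedra with nonempty interior, $\R^{d}$ itself included. It is a \emph{polyhedral cone} if it is invariant under the dilations about some point. A \emph{spherical polyhedron} of dimension $d\geq1$ is a set $C\cap S^{d}$, where $C\subseteq\R^{d+1}$ is a polyhedral cone about the origin. A \emph{space} is a bounded polyhedron, a polyhedral cone or a spherical polyhedron. Distances and balls refer to the ambient $\R^{d}$ or $S^{d}$.

On a space $M$ of dimension $d$, let $L_{M}$ be the operator of the form $\int|\nabla f|^{2}$ on $H^{1}_{0}(M)$ or $H^{1}(M)$. Set
\[
N_{M}:=\begin{cases}L_{M}^{1/2}&\text{if }M\subseteq\R^{d},\\ \big(L_{M}+\frac{(d-1)^{2}}{4}\big)^{1/2}&\text{if }M\subseteq S^{d},\end{cases}\qquad U_{M}(t):=e^{itN_{M}}.
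\]
We often write $N,U$ for the operators on $M$, and $N',U'$ for those on $M'$.

If $M$ is a polyhedral set and $x\in\overline{M}$, then $M_{x}$ is the polyhedral cone about $x$ that agrees with $M$ near $x$. If $M=C\cap S^{d}$ and $x\in\overline{M}$, then $C_{x}=\R x\times C'$ for a polyhedral cone $C'\subseteq x^{\perp}$, and we set $M_{x}:=C_{x}\cap S^{d}$. Again $M_{x}$ agrees with $M$ near $x$. We call $M$ a \emph{model}, and $x$ a \emph{vertex} of $M$, if $M_{x}=M$.

For $d\geq2$, a model with vertex $x$ is, in polar coordinates about $x$, the cone $CY$ or the suspension $\Sigma Y$ of a spherical polyhedron $Y\subseteq S^{d-1}$:
\[
CY=\{r\theta\mid r>0,\ \theta\in Y\},\qquad\Sigma Y=\{(\cos\ph,\theta\sin\ph)\mid0<\ph<\pi,\ \theta\in Y\}.
\]
Here we ignore the tip and the poles, which have capacity zero. If $y$ is any other point of the closure, with angular coordinate $\theta$, then
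\begin{equation}\label{eq:tangent}
(CY)_{y}=C(Y_{\theta})\quad\text{and}\quad(\Sigma Y)_{y}=\Sigma(Y_{\theta}).
\end{equation}
In particular, a vertex of a model $M$ is also a vertex of every $M_{y}$. This last fact is clear for $d=1$ as well.

\subsection{Separation of variables}

Let $Y\subseteq S^{d-1}$ and write $\nu:=N_{Y}$. Its spectrum is discrete and contained in $[\frac{d-2}{2},\infty)$. On $CY$, the Hankel transform
\[
\Ha f(\lambda):=\int_{0}^{\infty}(\lambda r)^{1-\frac d2}J_{\nu}(\lambda r)f(r)\,r^{d-1}\ud r
\]
is a unitary involution of $L^{2}(CY)=L^{2}(r^{d-1}\mathrm{d}r;L^{2}(Y))$. It commutes with $\nu$ and turns $N_{CY}$ into multiplication by $\lambda$ (see \cite{CT}).

On $\Sigma Y$ there is an orthogonal basis consisting of the functions
\begin{equation}\label{eq:eigen}
(\sin\ph)^{\kappa-\frac{d-2}{2}}\,C_{j}^{\kappa+1/2}(\cos\ph)\,e(\theta),\qquad\nu e=\kappa e,\quad j\geq0,
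\end{equation}
where $C_{j}^{\kappa+1/2}$ is a Gegenbauer polynomial, of the same parity as $j$. The corresponding eigenvalue of $N_{\Sigma Y}$ is $j+\kappa+\frac12$. Hence
\begin{equation}\label{eq:period}
U_{\Sigma Y}(\pi)f(\ph)=i\,U_{Y}(\pi)f(\pi-\ph).
\end{equation}

\subsection{Functional calculus}

Waves on a space travel with speed at most one. Therefore, if $M$ and $M'$ agree near $\supp(\wt\chi)$, if $\wt\chi=1$ on the $\veps$-neighborhood of $\supp(\chi)$, and if $F$ is even with $\supp(\wh F)\subseteq(-\veps,\veps)$, then
\begin{equation}\label{eq:local}
\chi F(N)=\chi F(N')\wt\chi.
\end{equation}
For $F$ of linear growth and smooth $\wt\chi$, this holds on the domain of $N$, by approximation.

A family $\mathcal{T}$ of operators on $L^{p}$ is \emph{$\ell^{2}$-bounded} if $\|(\sum_{j}|T_{j}f_{j}|^{2})^{1/2}\|_{p}\lesssim\|(\sum_{j}|f_{j}|^{2})^{1/2}\|_{p}$, uniformly over all choices of $T_{j}\in\mathcal{T}$.

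\begin{lemma}\label{lem:calculus}
Let $M$ be a space of dimension $d$. There is an integer $K=K(d)$ such that the following hold for all $p$.
\begin{enumerate}
\item\label{it:calc1} The operators $F(N)$ with $|\lambda^{j}F^{(j)}(\lambda)|\leq1$ for $\lambda\geq0$ and $j\leq K$ form an $\ell^{2}$-bounded family on $L^{p}(M)$.
\item\label{it:calc2} If $m(\lambda,\tau)$ vanishes for $\lambda\leq1$ and $|\partial_{\lambda}^{i}\partial_{\tau}^{j}m|\leq\lambda^{-i}|\tau|^{-j}$ for $i,j\leq K$, then $m(N,-i\partial_{y})$ has norm $O(1)$ on $L^{p}(\R_{y}\times M)$.
\item\label{it:calc3} If $M$ is bounded, then the eigenvalue counting function of $N$ and the suprema of its normalized eigenfunctions grow at most polynomially.
\end{enumerate}
\end{lemma}

\begin{proof}
Up to a null set, $M$ is a finite union of convex pieces. So balls in $M$ of radius $\rho\leq\operatorname{diam}(M)$ have volume comparable to $\rho^{d}$. Moreover, Nash's inequality for $H^{1}$ holds on each piece, and hence on $M$. Davies' method \cite{Davies} then bounds the heat kernel by $Ct^{-d/2}e^{-c\dist(x,y)^{2}/t}$ for $t\leq1$. This extends to all $t$ on cones, by scaling, and on bounded spaces the kernel is bounded for $t\geq1$. Part \eqref{it:calc3} follows.

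Under such Gaussian bounds, each operator in \eqref{it:calc1} is bounded on $L^{p}$, and its smooth dyadic pieces are dominated pointwise by the Hardy--Littlewood maximal operator (see \cite{DOS}). The first fact gives the Littlewood--Paley inequalities for $N$. The second fact and the Fefferman--Stein inequality then give \eqref{it:calc1}. For \eqref{it:calc2}, use the Littlewood--Paley inequalities in both variables. Expansion in a double Fourier series shows that each doubly dyadic piece of $m$ is dominated by the composition of the two maximal operators.
\end{proof}

Let $H^{\sigma,p}(M)$ be the space with norm $\|\lb N\rb^{\sigma}f\|_{p}$. By \eqref{it:calc1}, these spaces form a complex interpolation scale in $\sigma$, and
\begin{equation}\label{eq:crude}
[t\mapsto U(t)\lb N\rb^{-k}]\in C^{k-K-1}(\R;\La(L^{p}))\qquad(k>K).
\end{equation}

\section{Operators between the invariant spaces}\label{sec:invariant}

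We now define the class $\G$ and state our results for the models.

\subsection{The class $\G$}

For $A\in\La(L^{2}(M),L^{2}(M'))$, write
\[
A(t):=U'(-t)AU(t).
\]
Thus $A(t)$ is bounded on $L^{p}$ exactly when $A$ maps $U(t)L^{p}(M)$ to $U'(t)L^{p}(M')$.

\begin{definition}
The class $\G(M,M')$ consists of those $A$ such that $t\mapsto A(t)$ is a $C^{\infty}$ map from $\R$ to $\La(L^{p}(M),L^{p}(M'))$ for every $1<p<\infty$. Its seminorms are $\sup_{|t|\leq T}\|\partial_{t}^{j}A(t)\|_{p\to p}$. We write $\G(M):=\G(M,M)$. If the condition holds for $p=2$, we say that $A$ is \emph{$L^{2}$-smooth}.
\end{definition}

This definition is in the spirit of Cordes' description of pseudodifferential operators as smooth vectors for a group action \cite{Cordes}. Clearly $\G$ is closed under sums, compositions and adjoints. It contains every operator that intertwines $N$ and $N'$ and is bounded on all $L^{p}$. It is also closed under
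\[
\ad A:=N'A-AN=i\partial_{t}A(t)|_{t=0}.
\]
A function supported where $M$ and $M'$ agree is regarded as a multiplication operator from $L^{2}(M)$ to $L^{2}(M')$.

\begin{lemma}\label{lem:G}
\begin{enumerate}
\item\label{it:G1} If $A\in\G(M,M')$, then $t\mapsto A(t)$ is smooth with values in $\La(H^{\sigma,p}(M),H^{\sigma,p}(M'))$, for all $\sigma$ and $p$.
\item\label{it:G2} Let $A$ be $L^{2}$-smooth and let $I$ be an open interval. Suppose that, for all $p$ and $\eta\in C_{c}^{\infty}(I)$, the norm on $L^{p}$ of $\int\eta(t)e^{ikt}A(t)\ud t$ grows at most polynomially in $k\in\R$. Then $t\mapsto A(t)$ is smooth on $I$ with values in $\La(L^{p}(M),L^{p}(M'))$, for all $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
For \eqref{it:G1} with integer $\sigma\geq0$, apply $(N')^{\sigma}A=\sum_{j}\binom{\sigma}{j}(\ad^{j}A)N^{\sigma-j}$ to $A(t)$ and its derivatives. Interpolation and duality give the other $\sigma$. In \eqref{it:G2}, the integral is $O(\lb k\rb^{-\infty})$ on $L^{2}$, and hence on every $L^{p}$ by interpolation. Now use Fourier inversion.
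\end{proof}

\subsection{Results for the models}

Let $Y,Y'\subseteq S^{d-1}$ be spherical polyhedra, $d\geq2$, with associated operators $\nu,\nu'$ and Hankel transforms $\Ha,\Ha'$. An operator from $L^{2}(Y)$ to $L^{2}(Y')$ acts on cones and suspensions in the angular variable. The next three theorems are proved in Sections \ref{sec:transplant}, \ref{sec:cones} and \ref{sec:suspensions}, independently of Section \ref{sec:iteration}.

\begin{theorem}\label{thm:transplant}
Let $A\in\G(Y,Y')$. Then $A^{\sharp}:=\Ha'A\Ha$ intertwines $N_{CY}$ and $N_{CY'}$. For each $p$ it maps $L^{p}(CY)$ to $L^{p}(CY')$, with norm controlled by finitely many seminorms of $A$.
\end{theorem}

We call $(h,A)$ an \emph{admissible pair} in either of the following cases:
\begin{enumerate}
\item[(a)] $h\in C_{c}^{\infty}((0,\infty))$ and $A\in\G(Y,Y')$;
\item[(b)] $h\in C_{c}^{\infty}(\R)$ is even, $Y=Y'$ and $A=I$.
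\end{enumerate}

\begin{theorem}\label{thm:cones}
If $(h,A)$ is admissible, then $h(r)A\in\G(CY,CY')$. When $A$ and a compact set containing $\supp(h)$ are fixed, each seminorm of $hA$ is controlled by finitely many derivatives of $h$.
\end{theorem}

\begin{theorem}\label{thm:suspensions}
Let $(h,A)$ be admissible, with $h$ constant near $0$ and supported in $(-1,1)$. Suppose that $U_{Y}(\pi)$ and $U_{Y'}(\pi)$ are bounded on $L^{p}$ for all $p$. Then $h(\ph)A\in\G(\Sigma Y,\Sigma Y')$.
\end{theorem}

\section{Parametrix and iteration}\label{sec:iteration}

In this section the main results are deduced from the three theorems above.

\subsection{Gluing the models}

A \emph{bump about $x$} is a smooth real function of $\dist(\cdot,x)$ that equals $1$ near $x$ and is supported in the open ball $B(x,1)$.

\begin{definition}
A model $M$ is \emph{tame} if the following hold for each vertex $x$.
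\begin{enumerate}
\item[(T1)] Every bump about $x$ belongs to $\G(M)$.
\item[(T2)] For each $y\in\overline{M}\cap B(x,1)$ there is a real function $\psi\in\G(M,M_{y})$ that equals $1$ near $y$ and is supported where $M$ and $M_{y}$ agree.
\end{enumerate}
\end{definition}

In the next two statements we fix an ambient space, $\R^{d}$ or $S^{d}$, and assume that all models in it are tame.

\begin{lemma}\label{lem:transition}
Let $M,M'$ be models with vertices $x,x'$. Let $\chi$ be a function with compact support in $B(x,1)\cap B(x',1)$, and let $M$ and $M'$ agree near $\supp(\chi)$. Suppose that near each $y\in\overline{M}\cap\supp(\chi)$, $\chi$ coincides with a function $\chi_{y}\in\G(M_{y})$. Then $\chi\in\G(M,M')$.
\end{lemma}

\begin{proof}
For such $y$ one has $M_{y}=M'_{y}$. Take $\psi\in\G(M,M_{y})$ and $\psi'\in\G(M',M_{y})$ from (T2). Let $\rho_{y}$ be a bump about $y$, supported where $\psi=\psi'=1$ and $\chi=\chi_{y}$. By (T1) for $M_{y}$,
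\[
\rho_{y}=\psi^{*}\rho_{y}\psi\in\G(M),\qquad\chi\rho_{y}=(\psi')^{*}\chi_{y}\rho_{y}\psi\in\G(M,M').
\]
Finitely many of the sets $\{\rho_{y_{k}}=1\}$ cover $\overline{M}\cap\supp(\chi)$. Hence $\chi=\sum_{k}(\chi\rho_{y_{k}})\prod_{l<k}(1-\rho_{y_{l}})$ belongs to $\G(M,M')$.
\end{proof}

\begin{proposition}\label{prop:glue}
Let $M$ be a bounded space. Then there are finitely many points $x_{j}\in\overline{M}$, and operators $J_{j}\in\G(M,M_{x_{j}})$ and $E_{j}\in\G(M_{x_{j}},M)$, such that $\sum_{j}E_{j}J_{j}=I$. Moreover, for each $x\in\overline{M}$, every bump about $x$ with small enough support belongs to $\G(M,M_{x})$.
\end{proposition}

\begin{proof}
\emph{The charts.} By compactness, we can choose points $x_{j}$ and bumps $\rho_{j},\wt\rho_{j}$ about $x_{j}$ with the following properties. The sets $\{\rho_{j}=1\}$ cover $\overline{M}$, one has $\wt\rho_{j}=1$ on the $\veps$-neighborhood of $\supp(\rho_{j})$ for some $\veps>0$, and $M$ agrees with $M_{j}:=M_{x_{j}}$ near $\supp(\wt\rho_{j})$. We may prescribe $x_{1}$, and $\rho_{1}$ if its support is small. Set $\chi_{j}:=\rho_{j}\prod_{i<j}(1-\rho_{i})$, so that $\sum_{j}\chi_{j}=1$ on $M$. Let $J_{j}$ be multiplication by $\chi_{j}$ from $M$ to $M_{j}$, and let $E_{j}$ be multiplication by $\wt\rho_{j}$ from $M_{j}$ to $M$. Then $\sum_{j}E_{j}J_{j}=I$.

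Let $y\in\overline{M}$. Either $\rho_{i}$ and $\wt\rho_{i}$ vanish near $y$, or $M_{y}=(M_{i})_{y}$. In the latter case $x_{i}$ is a vertex of $M_{y}$, and both bumps belong to $\G(M_{y})$ by (T1). So every polynomial in the bumps coincides near $y$ with a function in $\G(M_{y})$. Lemma \ref{lem:transition} now gives
\begin{equation}\label{eq:transition}
\chi_{j}\in\G(M_{j}),\qquad T_{ji}:=\wt\rho_{j}\wt\rho_{i}\in\G(M_{i},M_{j}).
\end{equation}
Note that $E_{j}^{*}=\sum_{i}T_{ji}J_{i}$. It therefore suffices to show that $J_{j}\in\G(M,M_{j})$ for all $j$. The last assertion is then the case $j=1$.

\emph{The error term.} Let $g$ be a real even Schwartz function whose Fourier transform equals $1$ near $0$ and is supported in $(-\veps/2,\veps/2)$. Write $|\lambda|=F_{0}(\lambda)+F_{1}(\lambda)$ with $F_{0}:=|\cdot|*g$. On $[0,\infty)$ the function $F_{1}$ is smooth, and all its derivatives decrease rapidly. With $N_{j}:=N_{M_{j}}$, \eqref{eq:local} yields
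\[
J_{j}N-N_{j}J_{j}=Q_{j}E_{j}^{*}+R_{j},
\]
where
\[
Q_{j}:=\chi_{j}F_{0}(N_{j})-N_{j}\chi_{j}=-\ad\chi_{j}-\chi_{j}F_{1}(N_{j}),\qquad R_{j}:=J_{j}F_{1}(N).
\]
By \eqref{eq:transition}, $Q_{j}\in\G(M_{j})$. Next, $G_{k}:=\lb\cdot\rb^{-k}*g^{2}$ is an even symbol of order $-k$, comparable to $\lb\lambda\rb^{-k}$, with Fourier support in $(-\veps,\veps)$. By \eqref{eq:local} again,
\[
R_{j}=\chi_{j}\,G_{k}(N_{j})\,E_{j}^{*}\,(F_{1}/G_{k})(N).
\]
Since $k$ is arbitrary, \eqref{eq:crude} and \eqref{eq:transition} show that $R_{j}\in\G(M,M_{j})$.

\emph{The iteration.} Differentiate $J_{j}(t)f$ for $f$ in the domain of $N$, and integrate. This gives the Volterra system
\[
J_{j}(t)=J_{j}+i\int_{0}^{t}\Big(R_{j}(s)+\sum_{l}(Q_{j}T_{jl})(s)\,J_{l}(s)\Big)\ud s
\]
on $L^{2}$. Its coefficients are smooth functions with values in the bounded operators on $L^{p}$, for every $p$. On a bounded time interval, the $k$-th Picard increment therefore has norm at most $C^{k+1}/k!$ on $L^{p}$. So the iteration converges on every $L^{p}$ to a smooth solution. By uniqueness on $L^{2}$, this solution is $(J_{j}(t))_{j}$.
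\end{proof}

\subsection{Induction on the dimension}

\begin{proposition}\label{prop:tame}
All models in $S^{d}$, $d\geq1$, and in $\R^{d}$, $d\geq2$, are tame. Moreover, $U_{Y}(\pi)$ is bounded on $L^{p}(Y)$ for every spherical polyhedron $Y$ and all $p$.
\end{proposition}

\begin{proof}
Let $(\mathrm{P}_{d})$ be the statement that every model in $S^{d}$ is tame, and that $U(\pi)$ is bounded on all its $L^{p}$ spaces.

The models in $S^{1}$ are the circle and the half circles. On the circle, let $\Pi_{+}$ and $\Pi_{-}$ project onto the nonnegative and the negative frequencies. They are bounded on $L^{p}$, and on their ranges $U(t)$ is rotation by $t$ and $-t$. For smooth $\chi$, the operators $\Pi_{\mp}\chi\Pi_{\pm}$ have smooth kernels, and $(\Pi_{\pm}\chi\Pi_{\pm})(t)=\Pi_{\pm}\chi(\cdot\mp t)\Pi_{\pm}$. So $\chi\in\G(S^{1})$. Also, $U(\pi)$ is a rotation. A half circle is reduced to the circle by odd or even extension, which intertwines the operators $N$. This proves $(\mathrm{P}_{1})$.

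Assume $(\mathrm{P}_{d-1})$, and let $Y\subseteq S^{d-1}$ be a spherical polyhedron. By Proposition \ref{prop:glue},
\[
U_{Y}(\pi)=\sum_{j}E_{j}\,U_{Y_{x_{j}}}(\pi)\,J_{j}(\pi)
\]
is bounded on $L^{p}$. By \eqref{eq:period}, so is $U_{\Sigma Y}(\pi)$. Case (b) of Theorems \ref{thm:cones} and \ref{thm:suspensions} gives (T1) for $CY$ and $\Sigma Y$, and hence (T2) for $y=x$. If $y\neq x$ has angular coordinate $\theta$, let $\rho$ be a small bump about $\theta$. Then $\rho\in\G(Y,Y_{\theta})$, by Proposition \ref{prop:glue}. By \eqref{eq:tangent} and case (a) of the same theorems, (T2) holds with $\psi=h\rho$, where $h$ is a cutoff near the radial coordinate of $y$. So all models in $\R^{d}$ are tame, and $(\mathrm{P}_{d})$ holds.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:conemain}]
We show by induction on $n$ that $W$ and $V$ can both be chosen to intertwine the Laplacians. For $n=1$, use odd or even extension and a multiple of its adjoint. For $n\geq2$ write $M=CY$, and apply Proposition \ref{prop:glue} to $Y$. By Theorem \ref{thm:transplant}, $J_{j}^{\sharp}$ and $E_{j}^{\sharp}$ are $L^{p}$ bounded intertwiners between $CY$ and $C(Y_{x_{j}})$, and $\sum_{j}E_{j}^{\sharp}J_{j}^{\sharp}=I$. After a rotation, $C(Y_{x_{j}})=\R\times C_{j}$ for a polyhedral cone $C_{j}\subseteq\R^{n-1}$. Let $W_{j}$ and $V_{j}$ be the operators for $C_{j}$. Then
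\[
Wf:=\big((I\otimes W_{j})J_{j}^{\sharp}f\big)_{j}\quad\text{and}\quad V(g_{j})_{j}:=\sum_{j}E_{j}^{\sharp}(I\otimes V_{j})g_{j}
\]
have the required properties. Finally, $F(L)=VF(-\Delta)W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Proposition \ref{prop:glue} to $\Omega$, and let $W_{j},V_{j}$ be the intertwiners just constructed for the cone $\Omega_{x_{j}}$. Set $Bf:=(W_{j}J_{j}f)_{j}$ and $E(g_{j})_{j}:=\sum_{j}E_{j}V_{j}g_{j}$. The components of $B$ and $E$ lie in $\G(\Omega,\R^{n})$ and $\G(\R^{n},\Omega)$, and $EB=I$. Hence
\[
U_{\Omega}(t)=EBU_{\Omega}(t)=Ee^{it\sqrt{-\Delta}}B(t).
\]
The mapping properties follow from Lemma \ref{lem:G} \eqref{it:G1}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Enlarge $I$ so that it contains $[-1,1]$. After multiplying $B(t)$ by a cutoff in $t$ and taking the Fourier transform, we obtain
\begin{equation}\label{eq:superposition}
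e^{it\sqrt{L}}=\int_{\R}e^{ikt}\,E\,e^{it\sqrt{-\Delta}}B_{k}\ud k\qquad(t\in I),
\end{equation}
where $B_{k}:H^{\sigma,p}\to W^{\sigma,p}$ has norm $O(\lb k\rb^{-\infty})$. By Minkowski's inequality, \eqref{it:fixed}, \eqref{it:smoothing} and \eqref{it:strichartz} follow from the same estimates on $\R^{n}$. These are proved in \cite{Peral,Miyachi}, \cite{BD,GWZ} and \cite{KT}, respectively.

For \eqref{it:cluster}, let $q_{0}:=\frac{2(n+1)}{n-1}$. Take a Schwartz function $\chi$ with $|\chi|\geq1$ on $[0,1]$ and $\supp(\wh\chi)\subseteq[-1,1]$. By \eqref{eq:superposition},
\[
\chi(\sqrt{L}-\lambda)=\int_{\R}E\,\chi(\sqrt{-\Delta}+k-\lambda)B_{k}\ud k.
\]
The Stein--Tomas theorem gives $\|\chi(\sqrt{-\Delta}-\mu)\|_{2\to q_{0}}\lesssim\lb\mu\rb^{s(q_{0})}$ for $\mu\in\R$, which proves the case $q=q_{0}$. The case $q=\infty$ follows because $\|e^{-L/\lambda^{2}}\|_{q_{0}\to\infty}\lesssim\lambda^{n/q_{0}}$, and the other cases follow by interpolation.
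\end{proof}

\section{Transplantation between cones}\label{sec:transplant}

This section is devoted to Theorem \ref{thm:transplant}. We write $A^{\sharp}$ as a superposition of the operators $A(s)$, for bounded $s$, composed with multipliers.

\begin{proof}[Proof of Theorem \ref{thm:transplant}]
The intertwining property holds because $A$ commutes with multiplication by $\lambda$. Fix $p$. Let $e$ and $e'$ run through orthonormal eigenbases of $\nu$ and $\nu'$, with eigenvalues $\kappa$ and $\kappa'$. Since $\ad^{j}A$ is bounded on $L^{2}$ for every $j$,
\begin{equation}\label{eq:entries}
\lb Ae,e'\rb=O(\lb\kappa'-\kappa\rb^{-\infty}).
\end{equation}

\emph{The Mellin symbol.} By \cite[\S13.24]{Watson}, $\int_{0}^{\infty}J_{\kappa}(x)x^{z}\ud x=2^{z}\gamma(\kappa,z)$ for $z\in i\R$, where
\[
\gamma(\kappa,z):=\Gamma\big(\tfrac{\kappa+1+z}{2}\big)\big/\Gamma\big(\tfrac{\kappa+1-z}{2}\big).
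\]
So, in the sense of the Mellin transform, $\Ha$ maps $r^{z-d/2}e$ to $2^{z}\gamma(\kappa,z)\lambda^{-z-d/2}e$. The $(e',e)$ entry of $A^{\sharp}$ thus multiplies $r^{z-d/2}$ by $\lb Ae,e'\rb\gamma(\kappa,z)/\gamma(\kappa',z)$. As $\kappa,\kappa'\geq\frac{d-2}{2}$, this ratio is holomorphic for $|\operatorname{Re}z|<\frac d2$, and it is bounded on closed substrips.

Identify $L^{p}(CY)$ with $L^{p}(\R\times Y)$ through $f\mapsto e^{dy/p}f(e^{y}\theta)$, and shift the contour to $z=\frac d2-\frac dp+i\tau$, $\tau\in\R$. The entry becomes the Fourier multiplier in $y$ with symbol $\lb Ae,e'\rb m(\kappa',\kappa,\tau)$, where
\[
m(\kappa',\kappa,\tau):=\exp\Big(-\int_{\kappa}^{\kappa'}\Phi(\mu,\tau)\ud\mu\Big),\qquad\Phi:=\partial_{\kappa}\log\gamma.
\]
For $\operatorname{Re}w\geq c>0$ one has $(\Gamma'/\Gamma)(w)=\log w+O(|w|^{-1})$, and its $j$-th derivative is $O(|w|^{-j})$ for $j\geq1$. Hence
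\begin{equation}\label{eq:Phi}
\begin{gathered}
|\operatorname{Re}\Phi|\lesssim\lb\kappa\rb^{-1},\qquad|\operatorname{Im}\Phi|\leq\tfrac\pi2+O(\lb\kappa\rb^{-1}),\\
|\partial_{\kappa}^{i}\partial_{\tau}^{j}\Phi|\lesssim(1+\kappa+|\tau|)^{-i-j}.
\end{gathered}
\end{equation}
In particular, $|m|+|\tau\partial_{\tau}m|$ is bounded by a power of $1+\kappa+\kappa'$.

\emph{The main term.} Choose $\kappa_{0}\geq d$ such that $|\operatorname{Im}\Phi|\leq2$ for $\kappa\geq\kappa_{0}/2$. Let $\vartheta$ be smooth, equal to $0$ on $(-\infty,\kappa_{0}]$ and to $1$ on $[2\kappa_{0},\infty)$. Let $\zeta\in C_{c}^{\infty}((-\frac12,\frac12))$ equal $1$ on $[-\frac14,\frac14]$, and let $\eta\in C_{c}^{\infty}(\R)$ equal $1$ on $[-3,3]$. For $k\in\R$ set
\[
m_{k}(\kappa,\tau):=\vartheta(\kappa)\zeta(k/\kappa)\,m(\kappa+k,\kappa,\tau),\qquad A_{k}:=\frac{1}{2\pi}\int\eta(s)e^{isk}A(s)\ud s.
\]
By \eqref{eq:Phi} and Lemma \ref{lem:calculus} \eqref{it:calc2}, $m_{k}(\nu,-i\partial_{y})$ has norm $O(\lb k\rb^{2K})$ on $L^{p}$. Since $A\in\G$, the norm of $A_{k}$ on $L^{p}$ is $O(\lb k\rb^{-\infty})$. Therefore
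\[
T:=\int_{\R}A_{k}\,m_{k}(\nu,-i\partial_{y})\ud k
\]
is bounded on $L^{p}$. Its $(e',e)$ entry has symbol $\lb Ae,e'\rb\wt m$, where
\[
\wt m:=\int\eta(s)e^{-is(\kappa'-\kappa)}b(s,\kappa,\tau)\ud s,\qquad b(s,\kappa,\tau):=\frac{1}{2\pi}\int e^{isk}m_{k}(\kappa,\tau)\ud k.
\]

\emph{The remainder.} In the integral defining $b$, the exponent $isk-\int_{\kappa}^{\kappa+k}\Phi$ has $k$-derivative $is-\Phi(\kappa+k,\tau)$, of modulus at least $|s|/3$ if $|s|\geq3$. Each $k$-derivative of $\Phi(\kappa+k,\tau)$ or of $\zeta(k/\kappa)$ gains a factor $\kappa^{-1}$. Applying $\tau\partial_{\tau}$ produces a factor whose $j$-th derivative in $k$ is $O(\kappa^{1-j})$. Repeated integration by parts thus gives
\[
|b|+|\tau\partial_{\tau}b|=O\big((\kappa|s|)^{-\infty}\big)\qquad(|s|\geq3).
\]
By Fourier inversion, $\wt m-m_{\kappa'-\kappa}$ and its image under $\tau\partial_{\tau}$ are $O(\lb\kappa\rb^{-\infty})$. Moreover, $m-m_{\kappa'-\kappa}$ vanishes unless $\kappa\leq2\kappa_{0}$ or $|\kappa'-\kappa|\geq\kappa/4$, and in these cases $1+\kappa+\kappa'\lesssim\lb\kappa'-\kappa\rb$.

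By \eqref{eq:entries} and Mikhlin's theorem, the $(e',e)$ entry of $A^{\sharp}-T$ therefore has norm $O((1+\kappa+\kappa')^{-\infty})$ on $L^{p}(\R)$. By Lemma \ref{lem:calculus} \eqref{it:calc3}, the sum of the entries converges absolutely in $\La(L^{p}(\R\times Y),L^{p}(\R\times Y'))$. Only finitely many seminorms of $A$ are needed for this and for the bound on $T$.
\end{proof}

\section{Cutoffs on cones}\label{sec:cones}

Next we prove Theorem \ref{thm:cones}, by computing the kernel of $hA$ on the spectral side. At high frequency, $hA$ turns out to be a sum of intertwiners, each followed by an operator that changes the frequency by a bounded amount.

\begin{proof}[Proof of Theorem \ref{thm:cones}]
We let $t$ range over a bounded interval.

\emph{Reductions.} Let $\beta_{0}\in C_{c}^{\infty}([0,2))$ equal $1$ on $[0,1]$, and set $\beta(\lambda):=\beta_{0}(\lambda)-\beta_{0}(2\lambda)$. Write $P_{1}:=\beta_{0}(N)$ and $P_{\Lambda}:=\beta(N/\Lambda)$ for $\Lambda=2,4,8,\ldots$.

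Call a sequence $(X_{\Lambda})$ \emph{negligible} if $X_{\Lambda}$ is spectrally localized to $[0,C\Lambda]$ on both sides, is bounded by a power of $\Lambda$ on every $L^{p}$, and is $O(\Lambda^{-\infty})$ on $L^{2}$. By interpolation it is then $O(\Lambda^{-\infty})$ on every $L^{p}$. By \eqref{eq:crude}, $\sum_{\Lambda}X_{\Lambda}\in\G$.

One has $\Ha'hA\Ha F(\lambda')=\int_{0}^{\infty}(\lambda\lambda')^{1-\frac d2}k(\lambda',\lambda)F(\lambda)\lambda^{d-1}\ud\lambda$, where
\[
k(\lambda',\lambda):=\int_{0}^{\infty}h(r)J_{\nu'}(\lambda'r)AJ_{\nu}(\lambda r)\,r\ud r.
\]
The blocks $P'_{\Lambda'}hAP_{\Lambda}$ with $\Lambda'/\Lambda\notin[\frac14,4]$ are $O(\max(\Lambda,\Lambda')^{-\infty})$ on $L^{2}$. In case (a) this follows from Lemma \ref{lem:commutator}. In case (b) it follows from \eqref{eq:product}, which gives $\|k(\lambda',\lambda)\|=O(\lb\lambda-\lambda'\rb^{-\infty})$. These blocks are thus negligible, and so is any finite number of blocks. It remains to consider the sum over $\Lambda\geq16$ of
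\[
T_{\Lambda}:=\wt\beta(N'/\Lambda)\,hA\,\beta(N/\Lambda),\qquad\wt\beta:=\sum_{|j|\leq2}\beta(2^{j}\cdot).
\]

\emph{The kernel.} Let $\lambda,\lambda'\in[\Lambda/8,8\Lambda]$, and set $\xi(w):=(\lambda'\sin w,\lambda'\cos w-\lambda)$. We claim that, in $\La(L^{2}(Y),L^{2}(Y'))$,
\begin{equation}\label{eq:kernel}
k(\lambda',\lambda)=\sum_{l\in\Z}\Big(\int g_{l}(w,\xi(w))e^{-iw\nu'}\ud w\Big)A_{l}+O(\Lambda^{-\infty}).
\end{equation}
Here the seminorms of $A_{l}\in\G(Y,Y')$ are $O(\lb l\rb^{-\infty})$. The $g_{l}$ are Schwartz functions on $\R\times\R^{2}$, supported in $|w|\leq\frac{3\pi}{2}$, and each of their seminorms grows at most polynomially in $l$.

Let $\psi$ be as in Lemma \ref{lem:bessel}. In case (b), \eqref{eq:product} gives \eqref{eq:kernel} with the single term $A_{0}=I$, $g_{0}(w,\xi)=(2\pi)^{-2}\psi(w)\wh h(|\xi|)$. In case (a), use \eqref{eq:schlafli} for $J_{\nu'}$ and its complex conjugate for $J_{\nu}$. Up to $O(\Lambda^{-\infty})$, the kernel is
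\[
\frac{1}{(2\pi)^{2}}\iiint h(r)\psi(s)\psi(s+w)e^{ir(\lambda'\sin(s+w)-\lambda\sin s)}e^{-iw\nu'}A(s)\,r\ud r\ud s\ud w.
\]
Take $\psi_{1}\in C_{c}^{\infty}((-\pi,\pi))$ equal to $1$ on $\supp(\psi)$, and expand $\psi_{1}(s)A(s)=\sum_{l}e^{ils}A_{l}$. Then $A_{l}(t)=\frac{1}{2\pi}\int\psi_{1}(s)e^{-ils}A(s+t)\ud s$, so the $A_{l}$ decay as claimed. With $x=r(\cos s,\sin s)\in\R^{2}$, the phase equals $x\cdot\xi(w)$. Hence \eqref{eq:kernel} holds with
\[
g_{l}(w,\xi):=\frac{1}{(2\pi)^{2}}\int_{\R^{2}}e^{ix\cdot\xi}h(r)\psi(s)\psi(s+w)e^{ils}\ud x.
\]
The amplitude is smooth in $x$, because $h$ vanishes near $0$ and $\psi$ vanishes near $\pm\pi$. This proves the claim.

\emph{Rescaling.} The sum in \eqref{eq:kernel} contributes $\sum_{l}S_{l,\Lambda}A_{l}^{\sharp}$ to $T_{\Lambda}$, where $S_{l,\Lambda}$ acts on $CY'$. Since $A_{l}^{\sharp}$ is an intertwiner, $(S_{l,\Lambda}A_{l}^{\sharp})(t)=S_{l,\Lambda}(t)A_{l}^{\sharp}$. The substitution $\lambda'=\Lambda\rho$, $\lambda=e^{u/\Lambda}\lambda'$, $w=v/\Lambda$ gives
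\[
\Ha'S_{l,\Lambda}(t)\Ha'F(\lambda')=\iint G(u,v,\lambda'/\Lambda)\,e^{-iv\nu'/\Lambda}F(e^{u/\Lambda}\lambda')\ud u\ud v,
\]
with
\[
G(u,v,\rho):=e^{it(\lambda-\lambda')}\,\wt\beta(\rho)\beta(e^{u/\Lambda}\rho)\,\rho^{2}e^{(1+\frac d2)u/\Lambda}\,g_{l}(w,\xi(w)).
\]
On the support of $G$ one has $\rho\in[\frac18,8]$, $|u|\leq3\Lambda$ and $|v|\leq\frac{3\pi}{2}\Lambda$. There,
\[
|\xi|^{2}=(\lambda-\lambda')^{2}+4\lambda\lambda'\sin^{2}(w/2)\eqsim u^{2}+v^{2},
\]
and all derivatives of $\xi$ and of $\lambda-\lambda'$ with respect to $(u,v,\rho)$ are $O(1+|u|+|v|)$. Hence $G$ and its $t$-derivatives are Schwartz functions on $\R^{3}$, uniformly in $\Lambda$ and $t$, and each seminorm grows at most polynomially in $l$.

\emph{Summation.} Cut $G$ smoothly into pieces of unit size in $(u,v)$, and expand each piece in a Fourier series. This gives
\[
G(u,v,\rho)=\sum_{\alpha\in\Z^{5}}\gamma_{\alpha}\,a_{\alpha}(u)b_{\alpha}(v)c_{\alpha}(\rho).
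\]
Here $a_{\alpha}$ and $b_{\alpha}$ are translated and modulated copies of a fixed test function, $c_{\alpha}$ is a modulated copy of a fixed function in $C_{c}^{\infty}((0,\infty))$, and only terms with $\supp(a_{\alpha})\subseteq[-4\Lambda,4\Lambda]$ occur. For each $j$ one has $|\gamma_{\alpha}|\lesssim\lb\alpha\rb^{-j}\lb l\rb^{C_{j}}$, uniformly in $\Lambda$ and $t$. Accordingly,
\[
S_{l,\Lambda}(t)=\sum_{\alpha}\gamma_{\alpha}\,c_{\alpha}(N'/\Lambda)\,\wh{b}_{\alpha}(\nu'/\Lambda)\,D_{\alpha,\Lambda},
\]
where $D_{\alpha,\Lambda}f(r):=\int a_{\alpha}(u)e^{-du/\Lambda}f(e^{-u/\Lambda}r)\ud u$.

As $\Lambda$ varies, each of the three factors forms an $\ell^{2}$-bounded family on $L^{p}(CY')$, with a bound that is polynomial in $\alpha$. For the first two this is Lemma \ref{lem:calculus} \eqref{it:calc1}, on $CY'$ and on $Y'$. For the third, $r^{d/p}|D_{\alpha,\Lambda}f|$ is at most $C\lb\alpha\rb$ times the maximal function of $r^{d/p}f$ in the variable $\log r$, and the Fefferman--Stein inequality applies.

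So $\{S_{l,\Lambda}(t)\}_{\Lambda}$ is $\ell^{2}$-bounded, with a bound that is polynomial in $l$. These operators are localized on both sides to frequencies comparable to $\Lambda$. By the Littlewood--Paley inequalities, the partial sums of $\sum_{\Lambda}S_{l,\Lambda}(t)$ obey the same bound on $L^{p}$. The same argument applies to each $t$-derivative. By Theorem \ref{thm:transplant}, $A_{l}^{\sharp}$ has norm $O(\lb l\rb^{-\infty})$ on $L^{p}$. Hence the partial sums over $\Lambda$ of $\sum_{l}S_{l,\Lambda}A_{l}^{\sharp}$ are bounded in $\G$, and by \eqref{eq:kernel} the sequence $T_{\Lambda}-\sum_{l}S_{l,\Lambda}A_{l}^{\sharp}$ is negligible.

Thus $hA$ is the weak limit on $L^{2}$ of a bounded sequence in $\G$. The bounds on all $t$-derivatives pass to the limit, so $hA\in\G$. Each of them involves only finitely many derivatives of $h$.
\end{proof}

\section{Cutoffs on suspensions}\label{sec:suspensions}

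It remains to prove Theorem \ref{thm:suspensions}. The conformal map that we use preserves the slice $t=0$ but no other time slice. We therefore first restate Theorem \ref{thm:cones} as a bilinear estimate in space-time.

\begin{lemma}\label{lem:bilinear}
Let $b\in C_{c}^{\infty}(\R^{2})$. Suppose either that $\supp(b)\subseteq\R\times(0,\infty)$ and $A\in\G(Y,Y')$, or that $b(t,r)$ is even in $r$, $Y=Y'$ and $A=I$. Let $u$ and $u'$ be finite energy solutions of the wave equations on $CY$ and $CY'$. Then
\[
\Big|\int\lb b(t,\cdot)Au(t),u'(t)\rb\ud t\Big|\lesssim[u]_{p}\,[u']_{p'},
\]
where $[u]_{p}:=\|u(0)\|_{p}+\|\partial_{t}u(0)\|_{H^{-1,p}}$. For $b$ with support in a fixed compact set, the constant is controlled by finitely many derivatives of $b$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:calculus} we can write $u(t)=\sum_{\pm}U(\pm t)f_{\pm}(t)$, where $f_{\pm}$ and all their derivatives are locally bounded in $L^{p}$ by a multiple of $[u]_{p}$. The dependence on $t$ comes only from the low-frequency term $U(-t)\sin(tN)N^{-1}\beta_{0}(N)\partial_{t}u(0)$. Decompose $u'$ in the same way. By Theorem \ref{thm:cones},
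\[
g_{\pm}(t):=U'(\mp t)\,b(t,\cdot)A\,U(\pm t)f_{\pm}(t)
\]
is smooth and compactly supported, with values in $L^{p}$. The integrand is the sum over both signs of $\lb g_{\pm},f'_{\pm}\rb+\lb U'(\pm2t)g_{\pm},f'_{\mp}\rb$. The first term is bounded by H\"older's inequality. In the second, write $U'(\pm2t)=(1-\frac14\partial_{t}^{2})^{K}U'(\pm2t)\lb N'\rb^{-2K}$, integrate by parts and use \eqref{eq:crude}.
\end{proof}

Identify $CY$ with $\Sigma Y$ by stereographic projection, $r=\tan(\ph/2)$. The spherical metric is then $\omega_{0}^{2}$ times the flat one, where $\omega_{0}:=2/(1+r^{2})$.

\begin{lemma}\label{lem:stereo}
Let $a\in C_{c}^{\infty}(\R)$ be even. Then multiplication by $a(r)$ is bounded from $H^{-1,p}(\Sigma Y)$ to $H^{-1,p}(CY)$.
\end{lemma}

\begin{proof}
The two volume forms differ by the smooth even factor $\omega_{0}^{d}$. By duality and interpolation, it thus suffices to show that $a$ maps $H^{\sigma,p}(CY)$ to $H^{\sigma,p}(\Sigma Y)$ for $\sigma\in\{0,2\}$ and all $p$. The case $\sigma=0$ is clear. Since $\partial_{r}$ is tangent to the boundary, $a$ maps the domain of $L_{CY}$ into that of $L_{\Sigma Y}$, and
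\[
L_{\Sigma Y}(ag)=a_{0}L_{CY}g+a_{1}r\partial_{r}g+a_{2}g
\]
with bounded $a_{j}$ supported in $\supp(a)$. Choose an even $h\in C_{c}^{\infty}(\R)$ equal to $r^{2}$ near $\supp(a)$. There one has
\[
-4r\partial_{r}-2d=[L_{CY},h]=2(\ad h)N_{CY}+\ad^{2}h.
\]
The right-hand side maps $H^{1,p}(CY)$ to $L^{p}$, because $h\in\G(CY)$ by Theorem \ref{thm:cones}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:suspensions}]
Write $X:=h(\ph)A$, and let $s$ denote time on the suspensions. By \eqref{eq:period} and duality, $U(\pm\pi)$ and $U'(\pm\pi)$ are bounded on $L^{p}$. Since $X(s+\pi)=U'(-\pi)X(s)U(\pi)$, it suffices to prove that $X(s)$ is smooth on $(-2,2)$. By Lemma \ref{lem:commutator}, $X$ is $L^{2}$-smooth. By Lemma \ref{lem:G} \eqref{it:G2}, we then only need to show that for $\eta\in C_{c}^{\infty}((-2,2))$,
\begin{equation}\label{eq:goal}
\Big|\int\eta(s)e^{iks}\lb XU(s)f,U'(s)f'\rb\ud s\Big|\lesssim\lb k\rb^{C}\|f\|_{p}\|f'\|_{p'}.
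\end{equation}
By density, we may take $f$ and $f'$ to be finite sums of eigenfunctions.

The Penrose map $t\pm r=\tan\frac{s\pm\ph}{2}$ is a diffeomorphism from $\{|s|+|\ph|<\pi\}$ onto $\R^{2}$. With $\omega:=\cos s+\cos\ph$, one has
\[
\omega r=\sin\ph,\qquad\mathrm{d}s\ud\ph=\omega^{2}\ud t\ud r,\qquad\partial_{t}^{2}-\partial_{r}^{2}=\omega^{2}(\partial_{s}^{2}-\partial_{\ph}^{2}).
\]
Set $u:=\omega^{\frac{d-1}{2}}U(s)f$, and define $u'$ in the same way. The function $w:=r^{\frac{d-1}{2}}u=(\sin\ph)^{\frac{d-1}{2}}U(s)f$ satisfies
\[
0=\sin^{2}\ph\,(\partial_{s}^{2}-\partial_{\ph}^{2})w+(\nu^{2}-\tfrac14)w=r^{2}(\partial_{t}^{2}-\partial_{r}^{2})w+(\nu^{2}-\tfrac14)w,
\]
and this is the wave equation for $u$ on $CY$. By \eqref{eq:eigen}, $u$ is a finite sum of terms $r^{\kappa-\frac{d-2}{2}}c(t,r^{2})e(\theta)$ with $c$ smooth, so it lies locally in the domain of $L_{CY}$. Its Cauchy data are
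\[
u(0)=\omega_{0}^{\frac{d-1}{2}}f,\qquad\partial_{t}u(0)=i\,\omega_{0}^{\frac{d+1}{2}}N_{\Sigma Y}f.
\]

The integral in \eqref{eq:goal} equals $\int\lb bAu,u'\rb_{L^{2}(CY')}\ud t$, where $b:=\eta(s)e^{iks}h(\ph)\omega^{2}$. On the support of $b$ one has $|s|+|\ph|\leq3<\pi$, so $b$ has compact support in $(t,r)$. It is supported in $r>0$ in case (a), it is even in $r$ in case (b), and each of its derivatives grows polynomially in $k$.

By finite speed of propagation, the integral does not change if we multiply the Cauchy data of $u$ and $u'$ by a fixed even cutoff that equals $1$ on a large interval. After doing so, $[u]_{p}\lesssim\|f\|_{p}$ and $[u']_{p'}\lesssim\|f'\|_{p'}$, by Lemma \ref{lem:stereo}. Now Lemma \ref{lem:bilinear} gives \eqref{eq:goal}.
\end{proof}

\appendix

\section{Bessel functions and commutators}\label{app}

This appendix supplies the auxiliary facts used in Sections \ref{sec:cones} and \ref{sec:suspensions}. The first lemma contains variants of classical formulas.

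\begin{lemma}\label{lem:bessel}
Let $\psi\in C_{c}^{\infty}((-\frac{3\pi}{4},\frac{3\pi}{4}))$ be real, even and equal to $1$ on $[-\frac{2\pi}{3},\frac{2\pi}{3}]$. Then, uniformly in $\kappa\geq0$,
\begin{equation}\label{eq:schlafli}
J_{\kappa}(x)=\frac{1}{2\pi}\int\psi(s)e^{i(x\sin s-\kappa s)}\ud s+O(x^{-\infty})\qquad(x>0).
\end{equation}
Let $h$ be an even Schwartz function, and let $\wh h(|\xi|)$ be the Fourier transform of $h(|x|)$ on $\R^{2}$. Then, for $\kappa\geq0$ and $\lambda,\lambda'>0$,
\begin{equation}\label{eq:product}
\begin{aligned}
(2\pi)^{2}\int_{0}^{\infty}h(r)&J_{\kappa}(\lambda'r)J_{\kappa}(\lambda r)\,r\ud r\\
&=\int_{-\pi}^{\pi}\wh h\big(\sqrt{\lambda^{2}+\lambda'^{2}-2\lambda\lambda'\cos w}\big)e^{-i\kappa w}\ud w\\
&\quad-2\sin(\pi\kappa)\int_{0}^{\infty}\wh h\big(\sqrt{\lambda^{2}+\lambda'^{2}+2\lambda\lambda'\cosh y}\big)e^{-\kappa y}\ud y.
\end{aligned}
\end{equation}
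The last term is $O(\lb\lambda+\lambda'\rb^{-\infty})$, uniformly in $\kappa$.
\end{lemma}

\begin{proof}
By Schl\"afli's formula \cite[\S6.2]{Watson}, $2\pi J_{\kappa}(x)$ is the integral of $e^{i(x\sin s-\kappa s)}$ along the path from $-\pi-i\infty$ through $-\pi$ and $\pi$ to $\pi-i\infty$. Extend $\psi$ by zero to the vertical parts. Where $\psi\neq1$ on this path, $\cos s$ is real and at most $-\frac12$. So the derivative $x\cos s-\kappa$ of the phase has modulus at least $x|\cos s|$ there. Integrate by parts repeatedly along the path. The corners give no boundary terms, since the integrand is holomorphic near them. This proves \eqref{eq:schlafli}.

For $h(r)=e^{-ar^{2}}$ with $a>0$ one has $\wh h(\rho)=\frac\pi ae^{-\rho^{2}/4a}$. In this case \eqref{eq:product} follows by combining Weber's integral \cite[\S13.31]{Watson},
\[
\int_{0}^{\infty}e^{-ar^{2}}J_{\kappa}(\lambda'r)J_{\kappa}(\lambda r)\,r\ud r=\frac{1}{2a}e^{-(\lambda^{2}+\lambda'^{2})/4a}I_{\kappa}\Big(\frac{\lambda\lambda'}{2a}\Big),
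\]
with the formula \cite[\S6.22]{Watson}
\[
2\pi I_{\kappa}(z)=\int_{-\pi}^{\pi}e^{z\cos w-i\kappa w}\ud w-2\sin(\pi\kappa)\int_{0}^{\infty}e^{-z\cosh y-\kappa y}\ud y.
\]
Differentiation in $a$ gives \eqref{eq:product} for all even Hermite functions, and their span is dense in the even Schwartz functions. The continuity of the last term in $h$, and the final assertion, follow from $|\sin(\pi\kappa)|\leq\pi\kappa$.
\end{proof}

\begin{lemma}\label{lem:commutator}
Let $(M,M')$ be $(CY,CY')$ or $(\Sigma Y,\Sigma Y')$. Let $(h,A)$ be admissible, with $h$ constant near $0$, and supported in $(-1,1)$ in the case of suspensions. Set $\Pi_{m}:=\mathbf{1}_{[m,m+1)}(N)$ for integers $m\geq0$. Then
\[
\|\Pi'_{l}\,hA\,\Pi_{m}\|_{2\to2}=O(\lb l-m\rb^{-\infty}),
\]
and $hA$ is $L^{2}$-smooth.
\end{lemma}

\begin{proof}
Write $r$ for the radial variable in both cases. Away from the tip and the poles,
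\[
N^{2}=-\partial_{r}^{2}+c_{1}(r)\partial_{r}+c_{2}(r)\nu^{2}+c_{3}(r),
\]
with smooth $c_{j}$ and $c_{2}>0$. The operator $(N')^{2}$ has the same coefficients. If $g$ is a test function on the open radial interval, then
\begin{equation}\label{eq:elliptic}
\|g\,\partial_{r}^{a}\nu^{b}\Pi_{m}\|_{2\to2}\lesssim\lb m\rb^{a+b}.
\end{equation}
Indeed, replace each angular component $f(r)e(\theta)$, where $\nu e=\kappa e$, by $f(r)e^{i\kappa y}$. Interior estimates for the elliptic operator $-\partial_{r}^{2}+c_{1}\partial_{r}-c_{2}\partial_{y}^{2}+c_{3}$ give \eqref{eq:elliptic} for even $a+b$, and interpolation gives the odd orders.

Let $\delta X:=(N')^{2}X-XN^{2}$. One has $(\nu')^{2}A-A\nu^{2}=2(\ad A)\nu+\ad^{2}A$, and $[c_{2},g\partial_{r}^{a}]$ has order $a-1$. Hence $\delta$ maps an operator $g\,\partial_{r}^{a}A_{1}\nu^{b}$, with $A_{1}\in\G(Y,Y')$, to a sum of operators of the same form, in which $a+b$ has increased by at most one. In case (b), $\delta h$ is a sum of such operators with $a+b\leq1$. So in both cases $\|\delta^{j}(hA)\Pi_{m}\|\lesssim\lb m\rb^{j}$, by \eqref{eq:elliptic}.

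If $|l-m|\geq2$, then one of the intervals $[l^{2},(l+1)^{2}]$ and $[m^{2},(m+1)^{2}]$ lies above the other, at a distance $\mu\gtrsim|l-m|\lb m\rb$. The triangle inequality then gives $\|X\|\leq\mu^{-1}\|\delta X\|$ whenever $X=\Pi'_{l}X\Pi_{m}$. Applying this $j$ times proves the first assertion.

Each $t$-derivative of a block $X(t)$ multiplies its norm by at most $|l-m|+2$. The blocks with a fixed value of $l-m$ are mutually orthogonal, so summation over $l-m$ shows that $hA$ is $L^{2}$-smooth.
\end{proof}

\end{document}
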